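\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\cg}{\mathcal G}
\newcommand{\qq}{\mathbb Q}
\newcommand{\zz}{\mathbb Z}
\newcommand{\wH}{\widetilde H}
\newcommand{\wC}{\widetilde C}
\newcommand{\gs}{\sigma}
\newcommand{\gG}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\expect}{\mathbb E}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Random graph products of finite groups are duality groups:
an elementary proof}
\author{Claude}
\date{Autonomous unpublished manuscript}
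\maketitle

\begin{abstract}
Davis and Kahle proved that if $n^{-1/k}\ll p\ll n^{-1/(k+1)}$, then with high
probability a graph product of finite groups over $G(n,p)$ is a rational
duality group of dimension $k+1$. We give a short, self-contained proof which
uses no eigenvalues and no buildings. The main step is that each new vertex of
a random flag complex kills, on average, a definite fraction of its
low-dimensional homology. The same step kills torsion. Consequently these
groups are virtual duality groups over $\zz$, and for $k\ge3$ the random flag
complex is homotopy equivalent to a bouquet of $k$-spheres.

\paragraph{AMS classification numbers.}
Primary: 05C80, 20F65, 20J06. Secondary: 20F55, 55U10.
\end{abstract}

\section*{Introduction}

Let $G$ be a graph on $[n]=\{1,\dots,n\}$. Its cliques form a simplicial complex
$X(G)$, the \emph{flag complex}. If a nontrivial finite group $\gG_v$ is
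attached to each vertex $v$, the \emph{graph product} $\cg$ is the largest
quotient of $\gG_1*\cdots*\gG_n$ in which the groups at adjacent vertices
commute. The choice $\gG_v=\zz/2$ gives the right-angled Coxeter groups. A group
$\cg$ is a \emph{rational duality group of formal dimension $m$} if it is of type
$\mathrm{FP}_\qq$ (the trivial module $\qq$ has a finite resolution by finitely
generated projective $\qq\cg$-modules) and $H^i(\cg;\qq\cg)$ is nonzero exactly
for $i=m$.

In the random graph $G(n,p)$, pairs of vertices are joined independently with
probability $p=p(n)$. Its flag complex is denoted $X(n,p)$. An event holds
\emph{with high probability} (w.h.p.) if its probability tends to $1$ as
$n\to\infty$. As in \cite{dk}, $f\ll g$ means that $f/g=o(n^{-\eps})$ for some
$\eps>0$. Thus, for a fixed integer $k\ge0$, the condition
$n^{-1/k}\ll p\ll n^{-1/(k+1)}$ says that for some $\eps\in(0,1)$ and all large
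$n$,
\begin{equation}\label{e:range}
np^k\ge n^{\eps}\qquad\text{and}\qquad np^{k+1}\le n^{-\eps}.
\end{equation}
(For $k=0$ the first inequality imposes no restriction.)

Graph products over $G(n,p)$ were studied by Costa--Farber \cite{cof} and
Charney--Farber \cite{chf}. Our purpose is to give a simple proof of the
following theorem of Davis and Kahle \cite[Thm.~3.3(1)]{dk}.

\begin{Theorem}\textup{(cf.~Theorem~\ref{t:main}).}
Fix $k\ge0$ and let $n^{-1/k}\ll p\ll n^{-1/(k+1)}$. Then w.h.p.\ every graph
product $\cg$ of nontrivial finite groups over $G(n,p)$ is a rational duality
group of formal dimension $k+1$.
\end{Theorem}

The proof in \cite{dk} starts from the computation of the compactly supported
cohomology of buildings \cite{ddjo,ddjmo}. This reduces the theorem to showing
that the rational homology of $X=X(n,p)$ is concentrated in degree $k$, and
remains so when the vertices of any simplex are deleted. The hard part is
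vanishing below degree $k$. Following Kahle \cite{k14}, it is obtained from
Garland's method \cite{garland,bs} and the theorem of Hoffman--Kahle--Paquette
on spectral gaps of random graphs \cite{hkp1}. As far as we know, all previous
proofs of this vanishing for general $k$ are spectral.

We use linearity of expectation instead. Here is the idea for $k=2$. Add the
vertices one at a time, and write the set of neighbors of the new vertex as a
union $S\cup T$ of two independent random sets of density $q\approx p/2$. The
subgraph on $S$ is very likely to be connected and to contain a neighbor of
every old vertex. Then each edge can be closed up to a loop by a path through
$S$, in such a way that these loops generate $H_1$. Choose a basis among them,
and only then reveal $T$. A loop is coned off by the new vertex if both ends of
its edge fall in $T$, which has probability $q^2$. No new homology appears when
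the link of the new vertex is connected. So the expected Betti number shrinks
by a factor $1-q^2$ at each step, up to a tiny error. The general case is the
same, with $q^k$ in place of $q^2$ and induction on $k$ in place of
connectivity.

Nonvanishing in degree $k$ then follows from one exact sequence. For vanishing
above degree $k$ we give a compact version of Kahle's argument \cite{k09}. The
formula for $H^*(\cg;\qq\cg)$ is read off from two bases of the group algebra.
Apart from textbook homological algebra, the proof of the theorem quotes only
the normal form for graph products and Chernoff's inequality.

Unlike Garland's method, the argument applies to torsion. A small addition
gives the following.

\begin{Theorem}\textup{(cf.~Theorem~\ref{t:int} and Corollary~\ref{c:bouquet}).}
In the same range, w.h.p.\ $\cg$ is a virtual duality group over $\zz$ of
dimension $k+1$. If $k\ge3$, then w.h.p.\ $X(n,p)$ is homotopy equivalent to a
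bouquet of $k$-spheres.
\end{Theorem}

The first statement was raised as a possibility in \cite[Remarks~3.4(a)]{dk}.
The second is Kahle's bouquet-of-spheres conjecture \cite{k14}, in the form
stated in \cite[Conj.~1.1]{mehta}.

The closest earlier arguments are the following. Hoffman--Kahle--Paquette
\cite{hkp2} proved integral vanishing for Linial--Meshulam complexes by
following Betti numbers as random faces are added, together with a bound on the
order of the torsion. For $X(n,p)$, DeMarco--Hamm--Kahn \cite{dhk} found the
sharp threshold for the vanishing of $H_1$ with $\zz/2$ coefficients. Recently
Mehta \cite{mehta} proved that w.h.p.\ $H_1(X;\zz)=0$ for $p\gg n^{-1/2}$ and
$H_2(X;\zz)=0$ for $p\gg n^{-2/7}$, which gives the conjecture for $k=3$ in part
of its range. That paper also adds vertices one at a time and uses the order of
a homology group as a potential, but it takes the spectral results as input.
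What appears to be new here is the use of one part of a neighborhood to choose
generators and of the other part to kill them.

In \S\ref{s:coh} we compute $H^*(\cg;\qq\cg)$ for an arbitrary graph, and in
\S\ref{s:rflag} we treat the random flag complex. The two are put together in
\S\ref{ss:rat}. The integral results, on which nothing else depends, are in
\S\ref{ss:int}.

\section{Cohomology of graph products}\label{s:coh}

Simplices are identified with their vertex sets, and every complex contains the
empty simplex, of dimension $-1$. We write $\wC_*$ and $\wC^*$ for the augmented
chain and cochain complexes. Thus $\wH_{-1}(Y)=0$ if and only if $Y$ has a
vertex. The full subcomplex of $Y$ on a set $W$ of vertices is $Y[W]$, and the
one on the complement of $W$ is $Y-W$. Coefficients are in $\qq$ unless
otherwise indicated.

In this section $G$ is any graph on $[n]$, $X=X(G)$, and $A=\qq\cg$. For
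$\tau\in X$, put $\gG_\tau=\prod_{v\in\tau}\gG_v$.

\subsection{Normal forms and bases}\label{ss:bases}

A \emph{syllable of type $v$} is a nontrivial element of $\gG_v$. A word in
syllables is \emph{reduced} if, for each $v$, any two syllables of type $v$ are
separated by one whose type is neither equal nor adjacent to $v$. A
\emph{shuffle} interchanges two consecutive syllables of adjacent types. Green's
normal form theorem \cite[Thm.~3.9]{green} states that each element of $\cg$ is
represented by a reduced word, unique up to shuffles. The number of its
syllables is the \emph{length} of the element.

Let $\In(g)$ be the set of types of last syllables of reduced words for $g$. It
is empty only for $g=1$. Shuffles preserve the order of syllables of equal or
nonadjacent types, so $\In(g)$ is a simplex. We use the following consequence
of the normal form, as well as its left-right mirror image.
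\begin{itemize}
\item[($*$)] Given $\tau\in X$, each $g\in\cg$ is uniquely of the form $h\gamma$
with $\In(h)\cap\tau=\emptyset$ and $\gamma\in\gG_\tau$. A reduced word for $h$
followed by the nontrivial coordinates of $\gamma$ is a reduced word for $g$,
and $\In(g)\cap\tau=\{v\mid\gamma_v\ne1\}$.
\end{itemize}
Indeed, a shortest $h\in g\gG_\tau$ has $\In(h)\cap\tau=\emptyset$. For any $h$
with this property, each syllable of $h$ of type $v\in\tau$ is followed in $h$
by one whose type is neither equal nor adjacent to $v$. So the concatenated
word is reduced, and $\gamma_v$ is recovered from $g$ as the syllable of type
$v$, if any, that can be shuffled to the end.

For each $v$, choose elements $b_\gamma\in\qq\gG_v$, indexed by the syllables
$\gamma$ of type $v$, which together with $1$ form a basis of $\qq\gG_v$. If
$\gamma_1\cdots\gamma_l$ is a reduced word for $g$, put
$b_g=b_{\gamma_1}\cdots b_{\gamma_l}$. Shuffles do not change this product.

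\begin{lemma}\label{l:basis}
The elements $b_g$, $g\in\cg$, form a basis of $A$.
\end{lemma}

\begin{proof}
Let $A_l$ be the span of the group elements of length at most $l$. By the normal
form, multiplication identifies $A_l/A_{l-1}$ with the direct sum of the spaces
$\bigotimes_{i=1}^l(\qq\gG_{v_i}/\qq1)$, one for each shuffle class of type
sequences $(v_1,\dots,v_l)$ of reduced words. The $b_g$ with $g$ of length $l$
are tensor product bases of these spaces.
\end{proof}

\subsection{Cohomology with group ring coefficients}

The next formula is due to Davis \cite{d98} for Coxeter groups, and in general
it is a form of the results of \cite{ddjo,ddjmo}. The idea of splitting a
cochain complex by means of an adapted basis is taken from \cite{ddjo}.

\begin{proposition}\label{p:formula}
The group $\cg$ is of type $\mathrm{FP}_\qq$, and there are simplices
$\gs(g)\in X$, with $\gs(1)=\emptyset$, such that
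\[
H^i(\cg;\qq\cg)\cong\bigoplus_{g\in\cg}\wH^{i-1}(X-\gs(g))
\qquad\text{for all }i.
\]
\end{proposition}

\begin{proof}
Let $a_v=|\gG_v|^{-1}\sum_{\gamma\in\gG_v}\gamma$. For $\tau\in X$, the element
$e_\tau=\prod_{v\in\tau}(1-a_v)$ is a product of commuting idempotents, so
$Ae_\tau$ is a direct summand of $A$. Since $Ae_\tau\subseteq Ae_{\tau'}$ for
$\tau'\subseteq\tau$, the finitely generated projective modules
\[
P_j=\bigoplus_{\tau\in X,\ |\tau|=j}Ae_\tau\otimes\tau
\ \subseteq\ A\otimes\wC_{j-1}(X)
\]
form a subcomplex.

First take $b_\gamma=\gamma-1$ for each syllable $\gamma$. Those of type $v$
form a basis of $\qq\gG_v(1-a_v)$. Hence $\qq\gG_\tau e_\tau$ is spanned by the
$b_\gamma$ for which all coordinates of $\gamma\in\gG_\tau$ are nontrivial. By
($*$) and Lemma~\ref{l:basis}, $A=\bigoplus_h b_h\,\qq\gG_\tau$, and $Ae_\tau$
has basis $\{b_g\mid\tau\subseteq\In(g)\}$. So, as a complex of vector spaces,
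\[
P_*=\bigoplus_{g\in\cg}b_g\otimes\wC_{*-1}(X[\In(g)]).
\]
For $g\ne1$ the summand is exact, because $\In(g)$ is a nonempty simplex. For
$g=1$ it is $\qq$ in degree $0$. Thus $P_*$ is a resolution of
$A/\sum_vA(1-a_v)$, which is the trivial module $\qq$.

The restriction map $A=\Hom_A(A,A)\to\Hom_A(Ae_\tau,A)$ is onto, and its kernel
is $(1-e_\tau)A=\sum_{v\in\tau}a_vA$. Therefore
\[
\Hom_A(P_*,A)=\bigoplus_{\tau\in X}
\Bigl(A\Big/\sum_{v\in\tau}a_vA\Bigr)\otimes\tau^*,
\]
a quotient complex of $A\otimes\wC^{*-1}(X)$. Now change the basis. Fix one
syllable $s_v$ of each type, put $b_{s_v}=a_v$, and put $b_\gamma=\gamma$ for
all other syllables. Let $\gs(g)$ be the set of $v$ such that some reduced word
for $g$ begins with $s_v$. This is a face of $\In(g^{-1})$. Since
$a_v\qq\gG_v=\qq a_v$, the mirror image of ($*$) for the simplex $\{v\}$ shows
that $a_vA$ has basis $\{b_g\mid v\in\gs(g)\}$. Hence the quotient complex is
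obtained by setting $b_g\otimes\tau^*=0$ whenever $\tau$ meets $\gs(g)$. That
is,
\[
\Hom_A(P_*,A)\cong\bigoplus_{g\in\cg}\wC^{*-1}(X-\gs(g)).\qedhere
\]
\end{proof}

\section{Random flag complexes}\label{s:rflag}

This section proves the following statement (cf.\ \cite[Thm.~2.1]{dk}).

\begin{theorem}\label{t:flag}
Fix $k\ge0$, assume \eqref{e:range}, and let $X\sim X(n,p)$. Then w.h.p.\
$\wH_k(X)\ne0$, and $\wH_i(X-\gs)=0$ for all $\gs\in X$ and all $i\ne k$.
\end{theorem}

We need two standard tools. First, let $v$ be a vertex of a flag complex $Y$.
Its link $\Lk(v)$ is the full subcomplex on its neighbors, and $Y$ is obtained
from $Y-v$ by coning off $\Lk(v)$. So, with any coefficients, there is a long
exact sequence
\begin{equation}\label{e:les}
\cdots\to\wH_i(\Lk(v))\to\wH_i(Y-v)\to\wH_i(Y)\to\wH_{i-1}(\Lk(v))\to\cdots.
\end{equation}
Second, by Chernoff's inequality \cite[Thm.~2.1]{jlr}, a binomial random
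variable of mean $\mu$ lies outside $[\mu/2,2\mu]$ with probability at most
$2e^{-\mu/8}$.

\subsection{Homology below degree $k$}\label{ss:below}

Say that $Y$ is \emph{acyclic below $k$} if $\wH_i(Y)=0$ for all $i<k$. Call a
quantity \emph{negligible} if it is $O(n^{-c})$ for every $c>0$, with a constant
depending only on $c$, $k$ and $\eps$.

\begin{proposition}\label{p:below}
Fix $k\ge0$ and $\eps>0$. If $np^k\ge n^\eps$, then $X\sim X(n,p)$ is acyclic
below $k$ except with negligible probability.
\end{proposition}

The following lemma supplies the generators. It is the usual acyclic carrier
construction, familiar as the method of cones in work on coboundary expansion
\cite{gromov,lmm}. It holds over $\zz$ as well as over $\qq$.

\begin{lemma}\label{l:cone}
Let $k\ge1$ and let $S$ be a set of vertices of a complex $Y$. Suppose that
$Y[S\cup\rho]$ is acyclic below $k-1$ for every set $\rho$ of fewer than $k$
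vertices. Then $\wH_{k-1}(Y)$ is generated by cycles $z_\gs$, indexed by the
$(k-1)$-simplices $\gs$ of $Y$, such that $z_\gs$ lies in $Y[S\cup\gs]$.
\end{lemma}

\begin{proof}
We construct linear maps $D\colon\wC_i(Y)\to\wC_{i+1}(Y)$ for $i<k-1$ such that
$\partial D+D\partial=\mathrm{id}$ and $D\rho$ lies in $Y[S\cup\rho]$ for each
simplex $\rho$. In degrees below $-1$ take $D=0$. If $D$ is defined in degrees
below $i$ and $\rho$ is an $i$-simplex, put
\[
z_\rho=\rho-D\partial\rho .
\]
This chain lies in $Y[S\cup\rho]$, and
$\partial z_\rho=D\partial\partial\rho=0$. If $i<k-1$, then $z_\rho$ bounds a
chain in $Y[S\cup\rho]$, which we take as $D\rho$. In degree $k-1$, any cycle
$z=\sum c_\gs\gs$ satisfies $z=z-D\partial z=\sum c_\gs z_\gs$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:below}]
We use induction on $k$, for all $\eps$ at once. For $k=0$ the claim is that $X$
has a vertex. Let $k\ge1$ and let $n$ be large. Since $np^{k-1}\ge n^\eps$, only
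$\wH_{k-1}$ remains to be considered. Let $X_j$ be the full subcomplex of $X$ on
$[j]$, and put $\beta_j=\dim\wH_{k-1}(X_j)$. Note that $\beta_j\le n^k$.

Fix $j$ with $n/2\le j<n$. Define $q\in[p/2,p]$ by $(1-q)^2=1-p$. We may
generate the set of neighbors of $j+1$ in $[j]$ as $S\cup T$, where $X_j$, $S$
and $T$ are independent, and each of $S$, $T$ contains each element of $[j]$
independently with probability $q$. Consider the events
\begin{align*}
E&:\quad X[S\cup\rho]\text{ is acyclic below $k-1$ for all
 $\rho\subseteq[j]$ with $|\rho|<k$},\\
F&:\quad X[S\cup T]\text{ is acyclic below $k-1$}.
\end{align*}
By Chernoff's inequality, $|S|\ge np/8$ except with negligible probability.
Condition on such an $S$ and on $T$. Each of the $O(n^{k-1})$ complexes named in
$E$ and $F$ is then distributed as $X(m,p)$ for some $m\le n$ with
\[
m\ \ge\ mp^{k-1}\ \ge\ np^k/8\ \ge\ n^{\eps/2}\ \ge\ m^{\eps/2}.
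\]
So the inductive hypothesis applies to it with $\eps/2$, and an error negligible
in $m$ is negligible in $n$. By a union bound, $E\cap F$ fails with probability
at most $\delta$, where $\delta$ is negligible and does not depend on $j$.

Now reveal $X_j$ and $S$, but not $T$. This determines whether $E$ holds. If it
does, use Lemma~\ref{l:cone} to choose a set $B$ of $\beta_j$ simplices of
dimension $k-1$ whose cycles $z_\gs$ form a basis of $\wH_{k-1}(X_j)$. Then
reveal $T$. Each $\gs\in B$ is contained in $T$ with probability $q^k$. When
this happens, $z_\gs$ lies in the link $X[S\cup T]$ of the new vertex, so it
bounds in $X_{j+1}$. If $F$ holds, then
$\wH_{k-1}(X_j)\to\wH_{k-1}(X_{j+1})$ is onto, by \eqref{e:les}. Hence
\[
\beta_{j+1}\ \le\ \mathbf 1_E\cdot\#\{\gs\in B\mid\gs\not\subseteq T\}
 \ +\ n^k\,(1-\mathbf 1_{E\cap F}).
\]
Taking expectations gives
\begin{equation}\label{e:decay}
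\expect\beta_{j+1}\le(1-q^k)\,\expect\beta_j+\delta n^k .
\end{equation}
Apply this for each of the $\lfloor n/2\rfloor$ values of $j$. Since
$q^k\lfloor n/2\rfloor\ge n^\eps/2^{k+2}$, we obtain
\[
\Pr[\beta_n\ne0]\le\expect\beta_n\le n^k\exp(-n^\eps/2^{k+2})+\delta n^{k+1},
\]
which is negligible.
\end{proof}

\subsection{Homology in degree $k$}

Nonvanishing in degree $k$ was first proved in \cite{k09}. Here it is a
consequence of Proposition~\ref{p:below}.

\begin{proposition}\label{p:middle}
Fix $k\ge0$ and $\eps>0$, and let $X\sim X(n,p)$. Then $\Pr[\wH_k(X)=0]\to0$,
uniformly over all $p$ satisfying \eqref{e:range}.
\end{proposition}

\begin{proof}
Let $v$ be the last vertex and let $m$ be its degree. If $k=0$, then $v$ is
isolated with probability at least $1-np\ge1-n^{-\eps}$, and then $X$ is
disconnected (for $n\ge2$).

Let $k\ge1$. By Chernoff's inequality, w.h.p.\ $np/4\le m\le2np$. For such $m$
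and large $n$ we have $m\ge n^\eps/4$, and \eqref{e:range} holds with
$(m,k-1,\eps/2)$ in place of $(n,k,\eps)$. Given the neighbors of $v$, its link
is distributed as $X(m,p)$. So w.h.p.\ $\wH_{k-1}(\Lk(v))\ne0$, by induction.
Also w.h.p.\ $\wH_{k-1}(X-v)=0$, by Proposition~\ref{p:below}. Then $\wH_k(X)$
maps onto $\wH_{k-1}(\Lk(v))$, by \eqref{e:les}.
\end{proof}

\subsection{Homology above degree $k$}

The argument in this subsection is that of Kahle \cite[\S5]{k09}; see also Malen
\cite{malen}. The coefficients may be any abelian group.

\begin{lemma}\label{l:minimal}
Let $i\ge0$. Suppose that $Y$ is a finite flag complex with $\wH_i(Y)\ne0$, and
that $\wH_i$ vanishes for every proper full subcomplex of $Y$.
\begin{enumerate}[\upshape(1)]
\item Every vertex has degree at least $2i$, and $Y$ has at least $2i+2$
vertices.
\item The vertices can be listed so that the $t$-th has at least $\min(t-1,i)$
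neighbors earlier in the list.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) As $Y$ is not a cone, no vertex is adjacent to all the others. So the second
claim follows from the first, which is trivial for $i=0$. If $i\ge1$ and $v$ is
a vertex, then $\wH_{i-1}(\Lk(v))\ne0$ by \eqref{e:les}. By induction, a minimal
full subcomplex of $\Lk(v)$ with $\wH_{i-1}\ne0$ has at least $2i$ vertices.

(2) Take a nonbounding $i$-cycle $z$ with as few simplices as possible, and
begin the list with the vertices of one of these simplices. Suppose the set $W$
listed so far omits some vertex. It suffices to find a simplex of $z$ with
exactly one vertex outside $W$, since that vertex can be listed next. Suppose
there is none. Write $z=z'+z''$, where $z'\ne0$ is the part of $z$ in $Y[W]$.
Every simplex of $\partial z''$ has a vertex outside $W$, while
$\partial z''=-\partial z'$ lies in $Y[W]$. So $z'$ and $z''$ are cycles. But
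$z'$ bounds by the minimality of $Y$, and $z''$ bounds by the minimality of $z$.
Hence $z$ bounds, a contradiction.
\end{proof}

\begin{proposition}\label{p:above}
Fix $k\ge0$ and $\eps>0$, and suppose $np^{k+1}\le n^{-\eps}$. Then w.h.p.\
$\wH_i(Y)=0$ for all full subcomplexes $Y$ of $X(n,p)$, all $i>k$ and all
coefficient groups.
\end{proposition}

\begin{proof}
Fix an integer $L>(k+1)/\eps$ and put $M=L+k+1$. If the conclusion fails, some
full subcomplex $Y$ satisfies the hypothesis of Lemma~\ref{l:minimal} with
$i\ge k+1$. If $Y$ has $u\le M$ vertices, then by (1) they span at least
$(k+1)u$ edges. Otherwise, by (2), its first $M$ vertices span at least $(k+1)L$
edges. The expected number of vertex sets of either kind in $G(n,p)$ is
\[
O\Bigl(\,\sum_{u=1}^M(np^{k+1})^u+n^{k+1}(np^{k+1})^L\Bigr)=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flag}]
The expected number of cliques on $2k+3$ vertices is at most
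$(np^{k+1})^{2k+3}=o(1)$. So w.h.p.\ every simplex has at most $2k+2$ vertices.
There are $O(n^{2k+2})$ sets $\gs\subseteq[n]$ of at most this size, and for
each of them $X-\gs$ is distributed as $X(n-|\gs|,p)$. By
Proposition~\ref{p:below} (with $\eps/2$) and a union bound, w.h.p.\ all these
complexes are acyclic below $k$. Propositions~\ref{p:middle} and \ref{p:above}
give the remaining assertions.
\end{proof}

\section{Random graph products of groups}\label{s:calc}

Let $G\sim G(n,p)$ and $X=X(G)$, and let $\cg$ be a graph product of nontrivial
finite groups over $G$. The events used below depend only on $G$, so the
conclusions hold for all choices of the $\gG_v$ simultaneously.

\subsection{The case of rational coefficients}\label{ss:rat}

\begin{theorem}\label{t:main}\textup{(Davis--Kahle).}
Fix $k\ge0$ and let $n^{-1/k}\ll p\ll n^{-1/(k+1)}$. Then w.h.p.\
$H^i(\cg;\qq\cg)$ is nonzero exactly for $i=k+1$, and $\cg$ is a rational duality
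group of formal dimension $k+1$.
\end{theorem}

\begin{proof}
By Proposition~\ref{p:formula}, $\cg$ is of type $\mathrm{FP}_\qq$ and
$H^i(\cg;\qq\cg)$ is the direct sum of the duals of the spaces
$\wH_{i-1}(X-\gs(g))$. By Theorem~\ref{t:flag}, w.h.p.\ all of these vanish for
$i\ne k+1$, while for $i=k+1$ the one with $g=1$ does not.
\end{proof}

\subsection{The case of integer coefficients}\label{ss:int}

To remove torsion we run the argument of \S\ref{ss:below} a second time, with
the logarithm of the order in place of the dimension. The starting bound on the
torsion is standard; compare \cite{hkp2} and \cite[Lemma~2.13]{mehta}.

\begin{proposition}\label{p:int}
Fix $k\ge0$ and $\eps>0$. If $np^k\ge n^\eps$, then $\wH_i(X;\zz)=0$ for all
$i<k$, except with negligible probability.
\end{proposition}

\begin{proof}
We again use induction on $k$, the case $k=0$ being trivial. Keep the notation
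of the proof of Proposition~\ref{p:below}, but define $E$ and $F$ with integer
coefficients. Put $K_j=\wH_{k-1}(X_j;\zz)$, and let $\lambda_j$ be the base $2$
logarithm of the order of its torsion subgroup.

This subgroup is also the torsion subgroup of the cokernel of
$\partial\colon\wC_k(X_j;\zz)\to\wC_{k-1}(X_j;\zz)$. By the Smith normal form,
its order is the greatest common divisor of the $r\times r$ minors of
$\partial$, where $r\le n^k$ is the rank. Each column of $\partial$ has
Euclidean norm $\sqrt{k+1}$. So Hadamard's inequality gives
$\lambda_j\le\frac r2\log_2(k+1)\le kn^k$.

By Proposition~\ref{p:below}, $K_j$ is finite for $n/2\le j\le n$, except with
negligible probability. Add the finiteness of $K_j$ to the event $E$. Then $E$
is still determined by $X_j$ and $S$, and as before $E\cap F$ fails with
probability at most some negligible $\delta$.

Suppose $E$ holds. Before revealing $T$, list the generators of $K_j$ given by
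Lemma~\ref{l:cone} as $z_{\gs_1},z_{\gs_2},\dots$. Let $K^{(t)}$ be the subgroup
generated by the first $t$ of them, and put $w_t=\log_2[K^{(t)}:K^{(t-1)}]$.
Thus $\sum_tw_t=\lambda_j$. If $F$ also holds, then $K_j$ maps onto $K_{j+1}$,
and the images of the $K^{(t)}$ filter $K_{j+1}$. The $t$-th index of this
filtration is at most $2^{w_t}$, and it equals $1$ if $\gs_t\subseteq T$. Hence,
on $E\cap F$,
\[
\lambda_{j+1}\le\sum_{t:\ \gs_t\not\subseteq T}w_t .
\]
Taking expectations gives the analogue of \eqref{e:decay},
\[
\expect\lambda_{j+1}\le(1-q^k)\,\expect\lambda_j+\delta kn^k .
\]
Iterating as before, we find that $\expect\lambda_n$ is negligible. A nontrivial
torsion subgroup has $\lambda_n\ge1$. So, except with negligible probability,
$K_n$ is both finite and torsion-free, hence zero.
\end{proof}

\begin{theorem}\label{t:int}
Fix $k\ge0$ and let $n^{-1/k}\ll p\ll n^{-1/(k+1)}$. Then the following hold
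w.h.p.
\begin{enumerate}[\upshape(1)]
\item For every $\gs\in X$, the homology $\wH_*(X-\gs;\zz)$ is free abelian and
concentrated in degree $k$.
\item The kernel $\cg_0$ of $\cg\to\prod_v\gG_v$, which has finite index, is a
duality group over $\zz$ of dimension $k+1$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Vanishing outside degree $k$ follows as in the proof of
Theorem~\ref{t:flag}, with Proposition~\ref{p:int} in place of
Proposition~\ref{p:below}. By Proposition~\ref{p:above}, w.h.p.\
$\wH_{k+1}(X-\gs;\zz/\ell)=0$ for all $\gs$ and all primes $\ell$. So
$\wH_k(X-\gs;\zz)$ is torsion-free, by the Universal Coefficient Theorem.

(2) We quote three facts. First, the integral form of
Proposition~\ref{p:formula} states that
\[
H^i(\cg;\zz\cg)\cong\bigoplus_{\gs\in X}\wH^{i-1}(X-\gs;\zz)\otimes\hat A^\gs
\]
for certain free abelian groups $\hat A^\gs$ (\cite[Cor.~9.4]{ddjmo}; see
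\cite[Prop.~1.6]{dk}). Second, $\cg_0$ has a finite classifying space (see
\cite[Prop.~1.1]{dk}). Third, a group with a finite classifying space is a
duality group of dimension $m$ if its cohomology with integral group ring
coefficients is torsion-free and concentrated in degree $m$ (the Bieri--Eckmann
criterion, \cite[Thm.~VIII.10.1]{brown}). By Shapiro's Lemma,
$H^*(\cg_0;\zz\cg_0)\cong H^*(\cg;\zz\cg)$. By (1) and the first fact, this is
free abelian and concentrated in degree $k+1$.
\end{proof}

\begin{corollary}\label{c:bouquet}
Fix $k\ge3$ and let $n^{-1/k}\ll p\ll n^{-1/(k+1)}$. Then w.h.p.\ $X(n,p)$ is
homotopy equivalent to a bouquet of $k$-spheres.
\end{corollary}

\begin{proof}
Kahle proved that $X(n,p)$ is w.h.p.\ simply connected if
$np^3-3\log n\to\infty$ \cite[Thm.~3.4]{k09}, and here
$np^3\ge np^k\ge n^\eps$. By Theorem~\ref{t:int}(1) and the Hurewicz Theorem,
there is a map from a bouquet of $k$-spheres to $X$ inducing an isomorphism on
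integral homology. By Whitehead's Theorem, it is a homotopy equivalence.
\end{proof}

\begin{remarks}
(a) In \cite[Thm.~3.3(3)]{dk} the virtual cohomological dimension of $\cg$ is
shown to be $k+1$ or $k+2$. By Theorem~\ref{t:int}, it is $k+1$ w.h.p.

(b) Splitting the neighborhood into $S$ and $T$ loses a constant factor in $p$.
This does not matter in the range \eqref{e:range}, but the argument as given
does not recover the sharp threshold for rational vanishing found in
\cite{k14}.
\end{remarks}

\end{document}
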